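\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Exponential estimates for Bers slices and\\ quasifuchsian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\BB}{\mathbb B}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\bd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\hol}{\mathit{hol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
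Let $X$ be a closed Riemann surface of genus $g>1$. We show that in the Bers
embedding based at $X$, the Euclidean distance from a point $Y$ to the boundary
decays exponentially with the Teichm\"uller distance from $X$ to $Y$. We also
show that the Euclidean volume outside the Teichm\"uller ball of radius $r$
decays exponentially with $r$. Both estimates hold locally in quasifuchsian
space, and hence for projective structures with quasifuchsian holonomy, even
where components bump. As an application, the largest multiplier of a
pseudo-Anosov map at its doubly degenerate fixed point is at least a definite
power of its dilatation.
\end{abstract}

\section{Introduction}

Fix a closed oriented surface $S$ of genus $g>1$. We write $T(S)$ for its
Teichm\"uller space, $d_T$ for the Teichm\"uller distance, $P(S)$ for the space
of marked projective structures, and $R(S)$ for the space of conjugacy classes
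of non-elementary representations $\pi_1(S)\to\mathrm{PSL}_2(\C)$.
Simultaneous uniformization assigns to $X,Y\in T(S)$ a point $\rho(X,Y)$ of the
quasifuchsian space $\QF\subset R(S)$. For fixed $X$ these points form the
\emph{Bers slice} $B_X$, a bounded domain in the affine space $P(X)$ of
projective structures on $X$ \cite{Be}.

These domains are embedded in a complicated way. The preimage $Q(S)$ of $\QF$
under the holonomy map $\hol:P(S)\to R(S)$ has infinitely many components
\cite{Go2}. McMullen \cite{Mc2} found that $\QF$ self-bumps, and Ito \cite{It}
proved that any two components of $Q(S)$ have intersecting closures. The closure
of $\QF$ is not locally connected, by work of Bromberg \cite{Br2} and Magid
\cite{Ma}. Our purpose is to show that the embeddings nevertheless obey uniform
metric estimates. The model for such estimates is the following theorem
\cite{Ka}, which builds on McMullen's inflexibility theory \cite{Mc1}.

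\begin{thm}[Kapovich]
Let $\psi$ be a pseudo-Anosov mapping class and let $\rho_\psi\in\bd\QF$ be the
fiber group of its mapping torus. Then $\rho_\psi$ is a hyperbolic fixed point
of the action of $\psi$ on $R(S)$.
\end{thm}

Brock and Bromberg \cite{BB} extended inflexibility to manifolds with short
geodesics. Their estimates are exponential in the distance measured in the
$3$-manifold. When Margulis tubes are present, this distance can be as small as
the logarithm of $d_T(X,Y)$. For punctured tori, Minsky \cite{Mi1} and Miyachi
\cite{Miy} gave a precise description of the Bers boundary, which is then a
plane curve. Our main theorem gives estimates that are exponential in $d_T$
itself, in every genus and without any bound on the injectivity radius.

Let $(\Lambda,\D)$ denote either $(P(X),B_X)$ or $(R(S),\QF)$. Choose a
Hermitian metric on $\Lambda$ near $\overline\D$. Let $\vol$ be its volume and
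$\delta(\rho)$ the distance from $\rho$ to $\bd\D$.

\begin{thm}\label{main}
For every compact set $K\subset\overline\D$ there are $C,c>0$ such that:
\begin{enumerate}
\item every $\rho=\rho(X,Y)\in K\cap\D$ satisfies
$\delta(\rho)\le Ce^{-c\,d_T(X,Y)}$;
\item for every $r>0$,
\[
\vol\{\rho(X,Y)\in K\cap\D : d_T(X,Y)\ge r\}\le Ce^{-cr}.
\]
\end{enumerate}
For a Bers slice one may take $K=\overline{B_X}$.
\end{thm}

Since $d_T$ is the Kobayashi metric of $B_X$, statement (1) is the analogue in
several variables of the condition defining H\"older domains in the plane. To
pass from (1) to (2) we prove that the $\ep$-neighborhood of $K\cap\bd\D$ has
volume $O(\ep^c)$ (Proposition \ref{nbhd}). In particular the Bers boundary has
less than full upper Minkowski dimension. The boundary of the Mandelbrot set, in
contrast, has Hausdorff dimension two \cite{Sh}.

Let $V(\rho)$ denote the hyperbolic volume of the convex core.

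\begin{cor}\label{cor}
For every compact set $K\subset\overline\D$ there are $C,\ep>0$ such that:
\begin{enumerate}
\item $V(\rho)\le C\log(2+1/\delta(\rho))$ on $K\cap\D$;
\item the functions $e^{\ep d_T(X,Y)}$ and $e^{\ep V}$ are integrable on
$K\cap\D$.
\end{enumerate}
These statements and Theorem \ref{main} also hold for the pair $(P(S),Q(S))$,
with $X$, $Y$ and $V$ read from the holonomy.
\end{cor}

The method also makes Theorem 1.1 quantitative.

\begin{thm}\label{pa}
There is $c=c(g)>0$ such that, for every pseudo-Anosov class $\psi$ with
dilatation $\lambda_\psi$, the derivative of $\psi$ at $\rho_\psi$ has spectral
radius at least $\lambda_\psi^{\,c}$.
\end{thm}

\begin{rem}
Our exponents are not explicit. We also do not obtain the estimates for the
exotic components in an individual fiber $P(X)$.
\end{rem}

Our analytic tool is the spectral gap of Matsushima and Murakami \cite{MaMu},
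which also underlies \cite{HK} and \cite{BB}. The use of paths of short pants
decompositions goes back to Brock \cite{Bk}, Minsky \cite{Mi2} and Bowditch
\cite{Bow}. The passage from holes at many scales to a volume bound is the mean
porosity principle of Koskela and Rohde \cite{KR}.

Section 2 collects the background. In Section 3 we prove that derivatives of
traces grow exponentially and deduce Theorem \ref{main} (1). Section 4 proves
Theorem \ref{main} (2). Each of these two sections opens with an outline.
Corollary \ref{cor} and Theorem \ref{pa} are proved in Section 5.

\section{Preliminaries}

The letters $C$ and $c$ denote positive constants which may change from line to
line.

\subsection{Deformation spaces}

Every $\rho\in\overline\D$ is discrete and faithful. By Bonahon \cite{Bo}, the
manifold $N=\HH/\rho(\pi_1(S))$ is homeomorphic to $S\times\mathbb R$. Our
statements are local in $\Lambda$. We therefore work in a coordinate chart with
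its Euclidean metric, over which the representations are lifted holomorphically
to $\mathrm{SL}_2(\C)$. For a closed curve $\gamma$, let $\ell_\gamma$ be its
complex length and $l_\gamma\ge0$ its real length, and put
\[
s_\gamma=\tr_\gamma^2-4=4\sinh^2(\ell_\gamma/2).
\]
When a point $\rho$ has been fixed we write $\sigma_\gamma=|s_\gamma(\rho)|$. A
simple closed curve is \emph{short} if $\sigma_\gamma\le\sigma_0$. Here
$\sigma_0<1$ is a constant so small that the geodesic of a short curve has an
embedded tube of radius one.

Let $E$ be the set of points of $\bd\D$ without parabolic elements.

\begin{lem}\label{dense}
The set $E$ is dense in $\bd\D$.
\end{lem}

\begin{proof}
By Baire's theorem it suffices to show that each hypersurface $\{s_\gamma=0\}$
meets $\bd\D$ in a nowhere dense subset of $\bd\D$. Suppose that it contains
$B\cap\bd\D$ for some ball $B$ centered on $\bd\D$. Its complement in $B$ is
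connected and meets $\D$, so it lies in $\D$. But $s_\gamma$ is an open map, so
$\gamma$ is elliptic at some point of $B$. This is a contradiction.
\end{proof}

\subsection{Blocks}

An elementary move $P\to P'$ of pants decompositions replaces a curve $\gamma$
by a curve $\gamma'$ meeting it minimally. These two curves fill a one-holed
torus or a four-holed sphere $Z$. We call $Z$, together with the pair
$\{\gamma,\gamma'\}$, the \emph{block} of the move. The curves $\gamma,\gamma'$
are its \emph{inner curves}. The \emph{curves of $Z$} are its inner and boundary
curves. We also fix a \emph{third curve} $\gamma''\subset Z$ meeting both inner
curves minimally. Blocks have only two topological types, so each $\pi_1(Z)$ has
standard generators. The same is true of a pair of pants, whose curves are its
boundary curves.

\begin{lem}\label{cpt}
Let $Z$ be a block or a pair of pants, and let $M>0$. The representations
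$\pi_1(Z)\to\mathrm{SL}_2(\C)$ whose traces on the curves of $Z$ are bounded by
$M$ have bounded characters. The discrete faithful ones among them are conjugate
into a compact set of discrete faithful representations.
\end{lem}

\begin{proof}
By the Fricke relations, the character of a pair of pants is a polynomial in the
boundary traces. That of a block is a polynomial in the boundary traces and
$\tr_\gamma,\tr_{\gamma'},\tr_{\gamma''}$, and $\tr_{\gamma''}$ satisfies a monic
quadratic equation over the others. This gives the first assertion.

An irreducible pair $(A,B)$ with bounded character is conjugate to a bounded
pair. Limits of discrete faithful representations are discrete and faithful
\cite{Jo}, and in particular irreducible. For an irreducible pair the matrices
$I,A,B,AB$ form a basis, so any further generator is bounded in terms of traces.
\end{proof}

Let $\rho$ be discrete and faithful without parabolics. A pants decomposition,
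or a path of elementary moves, is \emph{$L$-bounded} at $\rho$ if all its curves
have real length at most $L$. An \emph{$L$-block} is the block of an $L$-bounded
move. By Lemma \ref{cpt}, each $L$-block and each pair of pants of an
$L$-bounded decomposition has a \emph{center}: a point of $\HH$ which its
standard generators move by at most $C(L)$. We take centers in the convex hull
of the limit set. We will use three standard facts.

\begin{itemize}
\item[(F1)] For every $R$ there is $\ep>0$ such that an element moving a point
by at most $R$ commutes with every element moving that point by at most $\ep$.
\item[(F2)] The injectivity radius at a center is bounded below, by (F1). Hence
at most $C(L,R)$ elements move a center by at most $R$.
\item[(F3)] An element of complex length $\ell$ and real length $l$ moves a
point at distance $r$ from its axis by the amount $d$ given by
\[
\sinh^2(d/2)=\sinh^2(l/2)+|\sinh(\ell/2)|^2\sinh^2r .
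\]
\end{itemize}

The next lemma is known in several forms; compare \cite{Bk,Bow}.

\begin{lem}\label{conn}
For every $L_1$ there is $L_0=L_0(g,L_1)\ge L_1$ such that any two pants
decompositions which are $L_1$-bounded at $\rho$ are joined by a path which is
$L_0$-bounded at $\rho$.
\end{lem}

\begin{proof}
Realize the two decompositions by pleated surfaces. By Tholozan \cite{Th}, the
marked hyperbolic surfaces which admit a marking-preserving map to $N$ with
Lipschitz constant less than $2$ form a connected open subset of $T(S)$. Join
the two pleated surfaces within this set, and choose Bers decompositions along
the way. This reduces the lemma to the case where $P$ and $P'$ have bounded
length on a single such surface.

Then $i(P,P')$ is bounded, so there are finitely many pairs $(P,P')$ up to
homeomorphism. For each of them choose a path which keeps the curves of
$P\cap P'$. Its curves are homotopic into the graph $P\cup P'$, with bounded
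combinatorial length. So their lengths are bounded.
\end{proof}

\subsection{Teichm\"uller distance}\label{teich}

Let $P_X$ be a Bers pants decomposition of $X$, and let $d_P$ be the distance in
the pants graph. For a simple closed curve $\gamma$, let $d_\gamma(X,Y)$ be the
distance between the projections of short markings of $X$ and $Y$ to the annulus
about $\gamma$. Put
\[
m_\gamma=d_\gamma(X,Y)+1/l_X(\gamma)+1/l_Y(\gamma).
\]
We use the following results, in which the constants depend only on $g$ and on a
sufficiently large threshold $k$.

\begin{itemize}
\item[(T1)] By the distance formulas of Rafi \cite{Ra} and Masur--Minsky
\cite{MM},
\[
d_T(X,Y)\le C\Bigl(1+d_P(P_X,P_Y)+\sum_{m_\gamma\ge k}\log m_\gamma\Bigr).
\]
\item[(T2)] If $m_\gamma\ge k$, then $\gamma$ is short in $\rho(X,Y)$ and
$m_\gamma\le C\sigma_\gamma^{-1/2}$. The same holds for a doubly degenerate
group with ending laminations $\nu^\pm$, with $m_\gamma=d_\gamma(\nu^-,\nu^+)$.
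This is the Length Bound Theorem of \cite{BCM}, combined with the estimate of
meridian coefficients in \cite[\S9]{Mi2}.
\item[(T3)] A path from $P$ to $P'$ involves at least $c\,d_P(P,P')$ distinct
curves \cite[\S3]{Bk}. So if it involves $n$ distinct blocks, then
$d_P(P,P')\le Cn$.
\end{itemize}

\subsection{Twisted forms}

Differential forms on $N$ take values in the flat $\mathfrak{sl}_2(\C)$-bundle,
which carries its canonical metric. Wedge products are taken with the trace
form. The first cohomology $H^1$ of this bundle is the tangent space of $R(S)$
at $\rho$. It has the symplectic form $\omega(\xi,\xi')=\int_S\xi\wedge\xi'$.

Let $A=\rho(\gamma)$. Its traceless part $A_0$ is a parallel section along any
loop representing $\gamma$. Up to a sign convention, for closed $\xi$ we have
\begin{equation}\label{period}
d\tr_\gamma(\xi)=\int_\gamma\tr(A_0\xi)=\omega(u_\gamma,\xi).
\end{equation}
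For simple $\gamma$, the class $u_\gamma$ is the infinitesimal twist along
$\gamma$ by $A_0$ \cite{Go1}.

\begin{lem}\label{gap}
Every smooth closed $2$-form $\beta$ with compact support equals $d\eta$ for a
smooth $1$-form $\eta$ with $\|\eta\|_{L^2}\le C\|\beta\|_{L^2}$. The constant
is universal.
\end{lem}

\begin{proof}
The Weitzenb\"ock formula gives
$\|d\alpha\|^2+\|d^*\alpha\|^2\ge c\|\alpha\|^2$ for compactly supported
$1$-forms $\alpha$; see \cite{MaMu} and \cite[\S1]{HK}. The bundle is self-dual,
so the Hodge star gives the same inequality for $2$-forms. Since $N$ is
complete, the Laplacian on $L^2$ $2$-forms has a bounded inverse, which
preserves closed forms. Take $\eta=d^*\Delta^{-1}\beta$.
\end{proof}

\section{Proof of the distance estimate}

Both parts of the main theorem rest on the following statement.

\begin{thm}\label{growth}
Let $K\subset\overline\D$ be compact and let $L>0$. There is $C$ with the
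following property. Let $\rho\in K$ have no parabolics, let $\B$ be a finite set
of $L$-blocks at $\rho$, and let $D\ge2$. For each short inner curve $\gamma$ of
$\B$, let $t_\gamma\in[\sigma_\gamma^{1/2},1]$. Suppose that on $T_\rho\Lambda$
\begin{itemize}
\item $\|d\tr_\gamma\|\le D$ for all inner and third curves $\gamma$ of $\B$, and
\item $\|d\tr_\gamma\|\le t_\gamma D$ for all short inner curves $\gamma$ of $\B$.
\end{itemize}
Then
\[
\#\B+\sum_{\gamma\ \mathrm{short}}\log(1/t_\gamma)\le C\log D .
\]
\end{thm}

Here is the plan. At each block we place closed $2$-forms dual to its curves,
and Lemma \ref{gap} turns them into tangent vectors (\S\ref{sites}). Using only
Stokes' theorem, we order the blocks so that each vector has a bounded total
effect on the earlier traces and a definite effect on a trace of its own block
(\S\ref{order}). A Gram determinant of the trace differentials then grows by a
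definite factor at each step (\S\ref{det}). It is essential to use a
determinant, because no single tangent vector need be expanded by all the
blocks.

In \S\ref{sites} and \S\ref{order} the constants depend only on $g$ and $L$.

\subsection{Sites and sources}\label{sites}

A \emph{site} is either a block of $\B$ or a short inner curve of $\B$. To each
site $i$ we attach a block $Z$, an inner curve $\gamma$ of $Z$, and a number
$t_i$. For a block we choose one of its inner curves and put $t_i=1$. For a
short curve $\gamma$ we choose a block of $\B$ in which it is inner and put
$t_i=t_\gamma$. The \emph{weight} of the site is $1+\log(1/t_i)$. It suffices to
bound the total weight.

Let $U_i\subset N$ be the image of the closed ball of radius $R$ about the
center of $Z$, where $R$ is a large constant. For a curve site we add the unit
tube about the geodesic of $\gamma$, and the perpendicular to this geodesic from
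the center. The set $U_i$ is connected and lies within distance $R$ of the
convex core.

A \emph{source} is a closed $2$-form $\beta=A_0\otimes\theta$, or a constant
multiple of one, where $\theta$ is a Thom form of a tubular neighborhood of an
embedded loop with holonomy $A$. It defines a functional $\phi$ and a class
$u\in H^1$ by
\[
\phi(\xi)=\int_N\beta\wedge\xi=\omega(u,\xi).
\]

\begin{lem}\label{source}
Each site $i$ has two sources $\beta,\beta'$ supported in $U_i$, with
$L^2$-norms at most $C$, such that $|\omega(u,u')|\ge c/t_i$. Here
$\phi=d\tr_\gamma/t_i$, and $\phi'$ is $d\tr_{\gamma'}$ or $d\tr_{\gamma''}$.
\end{lem}

\begin{proof}
The components of $Z-\gamma$ have irreducible holonomy. By the Mayer--Vietoris
sequence, the twist $u_\gamma$ therefore has non-zero restriction to $Z$. At an
irreducible representation of the free group $\pi_1(Z)$, the differentials of
the generating traces span the cotangent space. The twist preserves
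$\tr_\gamma$ and the boundary traces, so $d\tr_{\gamma'}(u_\gamma)$ and
$d\tr_{\gamma''}(u_\gamma)$ are not both zero. By Lemma \ref{cpt}, one of them
has modulus at least $c$.

Each of $\gamma,\gamma',\gamma''$ has a representative of bounded length near
the center. By (F2) it can be chosen embedded, with a tubular neighborhood of
definite radius. The section $A_0$ is bounded there. This gives sources of
bounded norm.

For a curve site we represent $\gamma$ by its geodesic instead. On the unit tube
we have $|A_0|\le C\sigma_\gamma^{1/2}\le Ct_i$, so this source is still bounded
after division by $t_i$.
\end{proof}

\begin{lem}\label{surf}
For each site $i$ there are a piecewise smooth map $F_i:S\to N$, homotopic to
the marking, and a compact set $K_i\supset U_i\cup F_i(S)$ such that:
\begin{enumerate}
\item the loops of the two sources of $i$ are homotopic within $K_i$ to the
images under $F_i$ of the corresponding curves of $S$;
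\item $K_i$ meets $U_j$ for at most $C$ sites $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P\to P'$ be an $L$-bounded move with block $Z$, and cut $S$ along
$P\cap P'$. The pieces are $Z$ and pairs of pants. Map the universal cover of
each piece equivariantly to $\HH$, sending a fundamental domain into a ball of
bounded radius about its center. Join each boundary loop to its closed geodesic
by the annulus ruled by perpendiculars to the geodesic. Gluing along the
geodesics gives $F_i$.

Let $K_i$ be $U_i\cup F_i(S)$, together with the similar annulus from
$F_i(\gamma)$ to its geodesic if $i$ is a curve site. Then (1) holds for large
$R$.

Fix a small $\ep>0$. By (F3), each point of $K_i$ either lies within $C(\ep)$ of
the center of a piece, or lies on a loop of length less than $\ep$ homotopic to
a curve of $P\cup P'$. On the other hand, a point of $U_j$ has a lift which is
moved a bounded amount by the standard generators if $j$ is a block site, and by
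the curve $j$ if it is a curve site. By (F2), the points of the first kind lie
in boundedly many $U_j$. By (F1), a point of the second kind can lie in $U_j$
only if $j$ is a curve of $P\cup P'$.
\end{proof}

A directed graph with out-degrees at most $C$ can be colored with $2C+1$ colors.
So every set of sites has a subset, carrying a definite fraction of its weight,
which is \emph{separated}: $K_i\cap U_j=\emptyset$ for all $i\ne j$ in the
subset.

\subsection{Ordering the sites}\label{order}

Let $F^-$ and $F^+$ be level surfaces of $N\cong S\times\mathbb R$ lying below
and above all the sets $U_i$. For a source $\beta$, take $\eta$ as in Lemma
\ref{gap} and let $v\in H^1$ be the class of its restriction to $F^-$.

\begin{prop}\label{tri}
The sites of a separated set can be numbered $1,\dots,n$ so that the following
holds. For each $j$ there are a functional $\phi_j$ and a class $v_j$, each
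coming from a source of the site $j$, such that
\[
\sum_{i<j}|\phi_i(v_j)|^2\le C,\qquad |\phi_j(v_j)|\ge c/t_j .
\]
\end{prop}

\begin{proof}
Let $\beta$ and $\beta'$ be sources of sites $i$ and $j$, possibly equal. Put
\[
\Omega=\omega(u,u'),\qquad
p=\int_N\beta\wedge\eta'-\omega(u,v'),\qquad
p'=\int_N\beta'\wedge\eta-\omega(u',v).
\]
Let $F:S\to N$ be homotopic to the marking and miss $U_i\cup U_j$. A homotopy
from $F^-$ to $F$ has a constant local degree $a$ over the connected set $U_i$,
and a constant local degree $a'$ over $U_j$. We orient so that $a=a'=1$ for
$F=F^+$. Stokes' theorem, applied to $\eta\wedge\xi$ and $\eta'\wedge\xi$ with
$\xi$ closed, gives
\begin{equation}\label{jump}
[F^*\eta]=v+au,\qquad [F^*\eta']=v'+a'u'.
\end{equation}
Applied to $\eta\wedge\eta'$, it gives
\[
\omega(v+au,v'+a'u')-\omega(v,v')
=a\int_N\beta\wedge\eta'-a'\int_N\beta'\wedge\eta ,
\]
which simplifies to
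\begin{equation}\label{key}
aa'\,\Omega=ap-a'p'.
\end{equation}
Taking $F=F^+$, we obtain
\begin{equation}\label{diff}
\Omega=p-p'.
\end{equation}

First let $\beta,\beta'$ be the two sources of one site $j$. Then $a=a'$ and
$\Omega\ne0$, so \eqref{key} and \eqref{diff} give $a^2=a$. Thus \emph{every
such local degree is $0$ or $1$}.

Moreover $\int\beta\wedge\eta'=\int\beta'\wedge\eta$, because $\eta\wedge\eta'$
and its differential are integrable and $N$ is complete. So \eqref{diff} reads
$\Omega=\phi'(v)-\phi(v')$. By Lemma \ref{source}, one of these two terms has
modulus at least $c/t_j$. This term defines $\phi_j$ and $v_j$.

Now let $i\ne j$, and let $a_{ij}\in\{0,1\}$ be the local degree of $F_i$ over
$U_j$. The form $\eta'$ is closed near $K_i$. By Lemma \ref{surf} (1) and
\eqref{jump},
\[
\int_N\beta\wedge\eta'=\omega(u,[F_i^*\eta'])=\omega(u,v')+a_{ij}\Omega .
\]
So $p=a_{ij}\Omega$, and in the same way $p'=-a_{ji}\Omega$.

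Suppose that $p\ne0$. Then $a_{ij}=1$ and $p=\Omega\ne0$. By \eqref{diff} we get
$p'=0$ and $a_{ji}=0$. For any third site $k$, equation \eqref{key} with $F=F_k$
gives $a_{ki}a_{kj}=a_{ki}$, that is, $a_{ki}\le a_{kj}$. Hence the height
$h(i)=\sum_{k\ne i}a_{ki}$ satisfies $h(i)<h(j)$.

Number the sites so that $h$ is non-increasing. For $i<j$ we must then have
$p=0$, that is, $\phi(v')=\int\beta\wedge\eta'$. The sources defining the
$\phi_i$ have bounded norms and disjoint supports. The Cauchy--Schwarz
inequality and Lemma \ref{gap} now give $\sum_{i<j}|\phi_i(v_j)|^2\le C$.
\end{proof}

\subsection{The determinant}\label{det}

\begin{proof}[Proof of Theorem \ref{growth}]
We first choose a base surface $F_0:S\to N$ homotopic to the marking. By
compactness of $K$, it can be taken uniformly Lipschitz for a fixed metric on
$S$. Let $U_0$ be the unit neighborhood of its image. The injectivity radius on
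$U_0$ is bounded below, by (F1). The trace differentials of finitely many closed
curves span the cotangent spaces of $R(S)$ along $K$, and they are represented
by bounded sources in $U_0$. So there is $A=A(K)$ such that
\begin{equation}\label{base}
\|[F_0^*\eta]\|\le A\|\eta\|_{L^2}\quad\text{whenever $\eta$ is closed on $U_0$}.
\end{equation}

Suppose that $\Lambda=R(S)$. As in Lemma \ref{surf}, only boundedly many $U_i$
meet $U_0$. We discard these sites. Each has weight at most $C\log D$. Indeed,
$\omega$ is uniformly non-degenerate along $K$, so
$c/t_i\le|\omega(u,u')|\le C\|\phi\|\|\phi'\|\le CD^2$. Over each remaining
$U_i$ the local degree of $F_0$ is $0$ or $1$. After exchanging the two ends if
necessary, the sites of degree $0$ carry half of the remaining weight, and we
keep only these. For their sources, $v=[F_0^*\eta]$ by \eqref{jump}.

Suppose that $\Lambda=P(X)$, and let the end facing $X$ be the lower one. Near
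infinity it is foliated by the Epstein surfaces $X\times\{t\}$, $t\ge t_0$; see
\cite{Br1}. By Nehari's bound, the metric there is uniformly comparable to
$dt^2+e^{2t}g_X$, and $X\times\{t\}$ is at distance at least $t-C$ from the
convex core. We take for $F_0$ the Epstein surface at a fixed large time. Then
all the $U_i$ lie above $U_0$, and again $v=[F_0^*\eta]$.

In this case we must check that $v$ is tangent to $P(X)$. The tangent vector
given by a quadratic differential $q(z)\,dz^2$ is represented, up to a constant
factor, by the holomorphic form $q(z)(\zeta-z)^2\partial_\zeta\,dz$ on $X$.
These classes form a Lagrangian subspace of $H^1$. The pullback $\xi$ of such a
form to the end has pointwise norm $O(e^{-2t})$, so it is square integrable. The
integral of $\eta\wedge\xi$ over $X\times\{t\}$ equals $\omega(v,\xi)$ for all
large $t$, and it is an integrable function of $t$. So it is zero. Hence $v$
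lies in the Lagrangian subspace.

In both cases we pass to a separated subset and apply Proposition \ref{tri}.
Define positive Hermitian forms on $T_\rho\Lambda$ by
\[
H_0=A^{-2}\|\cdot\|^2,\qquad H_j=H_{j-1}+|\phi_j|^2 .
\]
By \eqref{base} and Proposition \ref{tri} we have $H_{j-1}(v_j)\le C$. Therefore
\[
\frac{\det H_j}{\det H_{j-1}}
=1+\sup_{v\ne0}\frac{|\phi_j(v)|^2}{H_{j-1}(v)}\ge1+\frac c{t_j^2}.
\]
On the other hand $\|\phi_j\|\le D$, so
$\det H_n/\det H_0\le(1+nA^2D^2)^{6g-6}$. Taking logarithms, we obtain
\[
n+\sum_{j=1}^n\log(1/t_j)\le C\log(1+nA^2D^2).
\]
The term $\log n$ on the right is absorbed by $n$ on the left, and the theorem
follows.
\end{proof}

\begin{rem}
The proof shows that the sites with $U_i\cap U_0=\emptyset$ have total weight at
most $C_1\log D+C_2$, where $C_1$ depends only on $g$ and $L$.
\end{rem}

\subsection{Distance to the boundary}

Fix a pants decomposition $P_0$. For each of its curves fix an elementary move
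which replaces that curve, and call these the \emph{initial moves}. Their curves
have bounded length on any compact subset of $\Lambda$.

\begin{proof}[Proof of Theorem \ref{main} (1)]
Let $\rho=\rho(X,Y)\in K\cap\D$. We may assume that $\delta=\delta(\rho)$ is
small, since $d_T(X,Y)$ is bounded on compact subsets of $\D$.

By Bers' inequality, $P_X$ and $P_Y$ have bounded length at $\rho$. Each short
curve also lies in a decomposition of bounded length, as one sees on a pleated
surface realizing it. Join all these decompositions to $P_0$ by Lemma
\ref{conn}. Let $\B$ consist of the blocks of these paths and of the initial
moves. They are $L$-blocks with $L=L(K)$, and every short curve is an inner
curve of one of them.

On the ball of radius $\delta$ about $\rho$, each $\ell_\gamma$ is holomorphic
with positive real part. So $\|d\ell_\gamma\|\le2l_\gamma/\delta$ at $\rho$, and
hence $\|d\tr_\gamma\|\le\sigma_\gamma^{1/2}l_\gamma/\delta$. Theorem
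\ref{growth} applies with $D=C/\delta$ and $t_\gamma=\sigma_\gamma^{1/2}$.
Combining it with (T1)--(T3), we get
\[
d_T(X,Y)\le C\Bigl(1+\#\B+\sum_{\gamma\ \mathrm{short}}\log(1/\sigma_\gamma)\Bigr)
\le C\log(1/\delta). \qedhere
\]
\end{proof}

\section{Proof of the volume estimate}

Theorem \ref{main} (2) follows from Theorem \ref{main} (1) and the next
proposition, applied to a slightly larger compact set.

\begin{prop}\label{nbhd}
For every compact set $K\subset\overline\D$ there are $C,c>0$ such that the
$\ep$-neighborhood of $K\cap\bd\D$ has volume at most $C\ep^c$ for all small
$\ep$.
\end{prop}

We will show that most of the dyadic balls about a point of $E$ contain a hole
of definite relative size. Consider the blocks which stay bounded on the whole
of such a ball. By Theorem \ref{growth}, at most scales few new ones appear when
the radius is halved. Suppose that $E$ is almost dense in the ball at such a
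scale. A point of $E$ has bounded paths through infinitely many blocks. We
choose the point carefully, and show that boundedness on the half ball
propagates along these paths. This contradicts finiteness. The difficulty is to
propagate it across a move which replaces a short curve.

\subsection{Good scales}

We may assume that $K$ lies in one chart. Choose $k_0\ge1$ so that the closed
$2^{-k_0}$-neighborhood $K'$ of $K$ lies in that chart. Let $L_1$ exceed the
Bers constant and the lengths on $K'$ of the curves of the initial moves. Let
$L_0$ be given by Lemma \ref{conn}, and put $L=10L_0$.

A point of $E\cap K'$ is geometrically infinite. By \cite{Bo} it has pleated
surfaces leaving every compact set, so it has infinitely many $L_1$-bounded
decompositions. Hence the $L_0$-bounded paths from $P_0$ at this point involve
infinitely many blocks.

Fix $\rho\in E\cap K$. For $k\ge k_0$, let $B_k$ be the ball of radius $2^{-k}$
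about $\rho$. Let $\B_k$ be the set of blocks of those paths from $P_0$ whose
curves have real length at most $L$ \emph{at every point of $B_k$}. Let $\CC_k$
be the set of their inner curves. These sets increase with $k$, and $\B_{k_0}$
contains the blocks of the initial moves. For a block $Z$, let $k(Z)$ be the
first $k$ with $Z\in\B_k$.

Let $N_\gamma(k)$ be the number of blocks in $\B_k$ having $\gamma$ as one of
their curves. Put
\[
o_\gamma(k)=\sup_{B_k}|s_\gamma-s_\gamma(\rho)|,\qquad
q_\gamma(k)=\frac{o_\gamma(k)}{\max(o_\gamma(k),\sigma_\gamma)^{3/2}} .
\]
When $\ell_\gamma$ is small, $q_\gamma$ measures the variation of
$w_\gamma=2\pi i/\ell_\gamma$ on the ball. By the Schwarz lemma,
$o_\gamma(k+1)\le o_\gamma(k)/2$. Finally, put
\[
\Phi(k)=\#\B_k+\sum_{\gamma\in\CC_k}
\log^+\frac1{\max(o_\gamma(k),\sigma_\gamma^{3/2})} .
\]
Every term of $\Phi$ is non-decreasing in $k$.

By Lemma \ref{cpt} and Cauchy's estimate, Theorem \ref{growth} applies to each
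finite subset of $\B_k$, with $D=C2^k$ and
$t_\gamma=\min\bigl(1,\max(o_\gamma(k),\sigma_\gamma^{3/2})^{1/3}\bigr)$. A
curve which is not short contributes a bounded amount to $\Phi$. So $\B_k$ is
finite, and
\begin{equation}\label{budget}
\Phi(k)\le Ck
\end{equation}
uniformly in $\rho$.

Given $m$, we call $k$ \emph{good} for $\rho$ if the following hold.
\begin{itemize}
\item[(G1)] $\Phi(k+1)-\Phi(k)\le m$.
\item[(G2)] $\sum_{Z\in\B_k}2^{k(Z)-k}\le m$.
\item[(G3)] If $\gamma\in\CC_k$ and $N=N_\gamma(k)>m$, then $q_\gamma(k)\le1/N$
or $q_\gamma(k)\ge N^2$.
\end{itemize}

\begin{lem}\label{good}
There is $m$ such that, for all $\rho\in E\cap K$ and $n\ge4k_0$, at least $n/2$
of the integers in $[k_0,n)$ are good for $\rho$.
\end{lem}

\begin{proof}
By \eqref{budget}, the left sides of (G1) and (G2) have sum at most $Cn$ over
$k<n$. So each of these conditions fails at most $Cn/m$ times.

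As $k$ increases, $q_\gamma(k)$ grows by a factor of at least $\sqrt2$ at each
step while $o_\gamma\ge\sigma_\gamma$. After that it shrinks by a factor of at
least $2$ at each step. So a curve $\gamma$ violates (G3) at most
$C\log N_\gamma(n)$ times, and only if $N_\gamma(n)>m$. Since
$\sum_\gamma N_\gamma(n)\le6\#\B_n\le Cn$, condition (G3) fails at most
$Cn(\log m)/m$ times. It remains to take $m$ large.
\end{proof}

\subsection{Sides and offsets}\label{offs}

Let $\gamma$ be a simple closed curve, represented by $a\in\pi_1(S)$. A
\emph{side} of $\gamma$ is a pair of pants in $S$ with a chosen boundary
component isotopic to $\gamma$. For each side we choose a second boundary
component. It is represented by an element $b$ such that $a,b$ are standard
generators of the pair of pants. Up to inversion, $b$ is unique modulo
conjugation by powers of $a$.

Two sides are \emph{linked} by a block $Z$ in either of two cases.
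\begin{itemize}
\item The curve $\gamma$ is an inner curve of $Z$, and they are its two sides in
$Z$.
\item The curve $\gamma$ is a boundary curve of $Z$, and they are the sides at
one boundary component before and after the move.
\end{itemize}
A block gives at most two links for $\gamma$.

Let $\gamma$ be an inner curve of $Z$, and let $b,b'$ be the standard
representatives in $\pi_1(Z)$ of its two sides. Suppose that the pairs $(a,b)$
and $(a,b')$ have characters in a compact set of irreducible characters. Then
\begin{equation}\label{glue}
\begin{gathered}
\text{the holonomy of $Z$ is bounded up to conjugacy}\\
\text{if and only if that of $(a,b,b')$ is.}
\end{gathered}
\end{equation}
For a four-holed sphere, these three elements generate. For a one-holed torus,
the remaining generator conjugates one bounded irreducible pair to another, so
it is bounded.

Now let the holonomy $(A,B)$ of $(a,b)$ lie in a fixed compact set of
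irreducible pairs, with $A$ close to a parabolic. Write $A=\pm\exp H$ with the
principal logarithm, and let $w=2\pi i/\ell$, where $\pm\ell/2$ are the
eigenvalues of $H$. The matrix $AB-BA$ acts on the Riemann sphere as an
involution conjugating $A$ to $A^{-1}$. One of its fixed points is close to the
fixed points of $A$. The other stays away from them, and we call it the
\emph{foot} $f_b$. It depends holomorphically on $(A,B)$, and
$f_{aba^{-1}}=Af_b$.

An \emph{offset} from $b$ to $b'$ is a number $\mu\in\C$ with
$f_{b'}=\exp(\mu H)f_b$. It is determined modulo $w\Z$, and it is unique if $A$
is parabolic. Offsets are additive, and conjugating $b'$ by $a^p$ adds $p$.

\begin{lem}\label{offset}
In this situation, the holonomy $(A,B,B')$ of $(a,b,b')$ is bounded up to
conjugacy if and only if there is a bounded offset from $b$ to $b'$.
\end{lem}

\begin{proof}
If the triple is bounded, then both feet stay away from the fixed points of $A$,
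so there is a bounded offset. Conversely, normalize $(A,B)$ to be bounded. If
there is a bounded offset, the three points $f_{b'},Af_{b'},A^2f_{b'}$ are
uniformly separated. They are also uniformly separated in a normalization which
makes $(A,B')$ bounded. So the two normalizations differ by a bounded M\"obius
transformation.
\end{proof}

\subsection{Holes at good scales}

\begin{prop}\label{hole}
There is $\ep>0$ such that, whenever $k$ is good for $\rho\in E\cap K$, the ball
$B_k$ contains a ball of radius $\ep2^{-k}$ disjoint from $E$.
\end{prop}

\begin{proof}
Suppose not. Then there are points $\rho_n$ and good scales $k_n$ such that,
when $B_{k_n}$ is rescaled to the open unit ball $\BB$, the set $E$ becomes dense
in $\BB$ as $n\to\infty$. We pass to subsequences freely, and we usually omit
the index $n$.

Call a sequence of blocks or pairs of pants \emph{controlled} if the traces of
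its curves are bounded on each compact subset of $\BB$, uniformly in $n$. A
subsequence of its characters then converges locally uniformly. By Lemma
\ref{cpt} and the density of $E$, the limit is discrete and faithful at every
point of $\BB$. So the limit trace of each of its curves omits $(-2,2)$. It is
therefore either constant and equal to $\pm2$, or it omits $[-2,2]$. The limit
of the real length is accordingly zero or a positive pluriharmonic function. By
Harnack's inequality, for large $n$,
\begin{equation}\label{harnack}
l_\gamma\le L_0\text{ at a point of }\tfrac12\BB
\quad\Longrightarrow\quad l_\gamma\le L\text{ on }\tfrac12\BB
\end{equation}
for every curve $\gamma$ of a controlled sequence.

By (G1), the set $\B_{k+1}-\B_k$ has at most $m$ elements. We label them, and we
arrange that each labeled sequence is either controlled or has no controlled
subsequence. Let $\A$ consist of $\B_k$ and the controlled ones. Every sequence
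of blocks taken from $\A$ is controlled.

\medskip
\noindent{\bf Claim 1.} \emph{There are points $z_n\in E\cap\frac12\BB$ such
that every sequence of curves $\gamma\in\CC_k$ with $q_\gamma(k)\to\infty$
satisfies $|\im w_\gamma(z_n)|\ge c\,q_\gamma(k)$ for large $n$.}
\medskip

If $q_\gamma(k)\ge2$, then $2\sigma_\gamma^{3/2}\le o_\gamma(k)\le1/4$. Such a
curve contributes at least $\log2$ to $\Phi(k+1)-\Phi(k)$, so there are at most
$2m$ of them. We label them, and we arrange that $q_\gamma(k)$ is bounded or
tends to infinity for each label.

Consider a label of the second kind, and drop $\gamma$ and $k$ from the
notation. Then $\kappa=\max(o,\sigma)\le q^{-2}$ tends to $0$, and so does
$\sigma^{3/2}/o$. By (G1) we have $o(k+1)\ge e^{-m}o(k)$ for large $n$. So
$(s-s(0))/o$ converges to a \emph{non-constant} holomorphic function $f$ on
$\BB$. Recall that $\ell^2=s(1+O(s))$.

If $o/\kappa$ is bounded below, then $s/\kappa$ converges to a non-constant
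function $h$, and $\kappa^{1/2}w\to\pm2\pi i\,h^{-1/2}$. This limit is non-real
wherever $h\notin(-\infty,0]$, and $q\le\kappa^{-1/2}$.

If $o/\kappa\to0$, then $(w-w(0))/q$ converges to a non-zero multiple of $f$. So
$(\im w)/q$ tends either to $\pm\infty$ or to a non-constant pluriharmonic
function.

In both cases $|\im w|/q$ is locally bounded below, for large $n$, on a dense
open subset of $\BB$. We choose $z_n\in E$ converging to a point of $\frac12\BB$
which lies in all of these finitely many subsets. This proves Claim 1.

\medskip
Since $\A$ is finite, there is a path from $P_0$ which is $L_0$-bounded at $z_n$
and has a block outside $\A$. Let $P\to P'$ be the first move with such a block.
Let $Z$ be that block, and let $\gamma\in P$ be the curve which is replaced.

\medskip
\noindent{\bf Claim 2.} \emph{A subsequence of the blocks $Z$ is controlled.}
\medskip

This claim proves the proposition. Indeed, by \eqref{harnack} the path up to
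$P'$ then has lengths at most $L$ on $B_{k+1}=\frac12\BB$. So $Z$ lies in
$\B_{k+1}-\A$ and is controlled, contrary to the definition of $\A$.

To prove the claim, go back along the path to the last move which introduced
$\gamma$. If there is none, use the initial move of $\gamma\in P_0$. The block of
this move links the two sides which $\gamma$ had at that time. Each later change
of a side is again a link. After deleting repetitions, we obtain a chain of
distinct links, all from blocks of $\A$, which joins the two sides of $\gamma$
in $P$.

We choose representatives along the chain so that each link appears in its
standard form. The chain then runs from $b$ to $b''$, and the standard
representatives for $Z$ are $b$ and $b'=a^pb''a^{-p}$ for some $p\in\Z$. Fix a
compact ball $\BB'$ with $\frac12\BB\subset\BB'\subset\BB$. For large $n$, all
the sides in the chain have characters in a fixed compact set of irreducible
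characters over $\BB'$. By \eqref{glue}, it suffices to bound $(a,b,b')$ up to
conjugacy on $\BB'$. It is bounded at the point $z_n$, by Lemma \ref{cpt}.

\smallskip
\emph{Case 1: $\sigma_\gamma$ is bounded below.} At $\rho_n$, the centers of the
blocks of the chain are within a bounded distance of the geodesic of $\gamma$,
by (F3). By (F2) the chain has bounded length. Hence $(a,b,b'')$ is bounded on
$\BB'$. The limit trace of $\gamma$ omits $[-2,2]$, so $l_\gamma(z_n)\ge c$.
Boundedness at $z_n$ now forces $p$ to be bounded. So $(a,b,b')$ is bounded on
$\BB'$.

\smallskip
\emph{Case 2: $\sigma_\gamma\to0$.} Now $s_\gamma\to0$ locally uniformly, so
$o_\gamma(k+1)\to0$. Since $\gamma\in\CC_{k+1}$, condition (G1) shows that
$\gamma\in\CC_k$ and $o_\gamma(k)\to0$. Write $N=N_\gamma(k)$, $q=q_\gamma(k)$
and $w=w_\gamma$.

Over $\BB'$, the characters of the blocks of the chain approach a compact set of
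discrete faithful characters for which $\gamma$ is parabolic. Near this set, the
offset of a link is a bounded holomorphic Lipschitz function of the character.
By the Schwarz lemma, the character of a block $Z'\in\B_k$ has oscillation at
most $C2^{k(Z')-k}$ on $\BB$. There are at most $m$ other blocks in $\A$. We add
the offsets along the chain and use (G2). This gives a holomorphic offset $\mu$
from $b$ to $b''$ with
\[
|\mu|\le CN,\qquad \operatorname{osc}_{\BB'}\mu\le C .
\]
By Lemma \ref{offset} there is $j\in\Z$ such that
\begin{equation}\label{lattice}
|\mu+p+jw|\le C\quad\text{at }z_n .
\end{equation}
In particular $|j|\,|\im w(z_n)|\le CN$. By Lemma \ref{offset} again, it
suffices to show that $jw$ has bounded oscillation on $\BB'$, for then
\eqref{lattice} holds throughout $\BB'$. By (G3) we may assume that either
$q/N\to\infty$ or $qN$ is bounded.

If $q/N\to\infty$, then Claim 1 gives $j=0$ for large $n$.

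If $qN$ is bounded, then $o_\gamma(k)/\sigma_\gamma\to0$. So $w$ is holomorphic
on $\BB$, with oscillation at most $Cq\le C/N$. We claim that $|\im w(z_n)|$ is
bounded below. If not, Dirichlet's theorem gives integers $(p_n,j_n)\ne(0,0)$
with $p_n+j_nw(z_n)\to0$, and $p_n\ne0$ because $|w|\to\infty$. In a bounded
normalization of the discrete faithful pair $(A,B)$ at $z_n$, we then have
$A^{p_n}\to\pm I$. This contradicts (F1). Hence $|j|\le CN$, and $jw$ has bounded
oscillation.
\end{proof}

\subsection{Volume of a neighborhood of the boundary}

\begin{proof}[Proof of Proposition \ref{nbhd}]
By Lemma \ref{dense}, after enlarging $K$ it suffices to treat $E\cap K$.
Consider the Whitney cubes $W$ of the complement of its closure which lie within
distance one of it.

Let $y$ be within $2^{-n}$ of a point $\rho\in E\cap K$, where $n\ge4k_0$. For
each good $k<n$, Proposition \ref{hole} gives a cube of size comparable to
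$2^{-k}$ within distance $2^{1-k}$ of $y$. So, for a suitable constant $M$,
Lemma \ref{good} shows that the function $G=\sum_W\mathbf 1_{MW}$ satisfies
$G(y)\ge cn$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Let $p\ge2$, let
$p'$ be the dual exponent, and let $h\ge0$. The cubes are disjoint and have
bounded total volume, so
\[
\int Gh\le C\sum_W\int_W\mathcal Mh\le C\|\mathcal Mh\|_{p'}\le Cp\|h\|_{p'} .
\]
Thus $\|G\|_p\le Cp$, and $e^{c'G}$ is integrable on bounded sets for some
$c'>0$. By Chebyshev's inequality, the $2^{-n}$-neighborhood of $E\cap K$ has
volume at most $Ce^{-cc'n}$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Consequences of the main theorem}

\begin{proof}[Proof of Corollary \ref{cor}]
By Brock \cite{Bk}, $V(\rho(X,Y))$ is bounded by an affine function of the
Weil--Petersson distance from $X$ to $Y$. Hence it is bounded by an affine
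function of $d_T(X,Y)$. So (1) and (2) follow from the corresponding parts of
Theorem \ref{main}.

The holonomy map is a local biholomorphism, by the theorem of Hejhal, Earle and
Hubbard (see \cite[Theorem 2.1]{It}), and $Q(S)=\hol^{-1}(\QF)$. A compact subset
of $\overline{Q(S)}$ is covered by finitely many open sets on which $\hol$ is
bi-Lipschitz. So all the estimates pass to $(P(S),Q(S))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pa}]
Let $r_\psi$ be the spectral radius of the derivative of $\psi$ at $\rho_\psi$.
The derivative is symplectic, so its inverse has the same spectral radius. In
this proof $C$ and $L$ depend only on $g$, while the terms $O(1)$ and $o(n)$ may
depend on $\psi$.

The mapping torus is closed. So $\rho_\psi$ has no parabolics, and its short
curves form finitely many $\psi$-orbits. Let $\Sigma$ be the sum of
$\log(1/\sigma_\gamma)$ over these orbits. Take a decomposition $P$ of bounded
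length, and join it to $\psi P$ by Lemma \ref{conn}. By the same lemma, each
short curve is an inner curve of an $L$-block. Let $\B$ be a finite set of
$L$-blocks which contains the blocks of the path and one such block for each
orbit of short curves.

We apply the remark after the proof of Theorem \ref{growth} to
$\bigcup_{0\le j<n}\psi^j\B$, with $t_\gamma=\sigma_\gamma^{1/2}$ and
$\log D=n\log r_\psi+o(n)$. The discarded sites have total weight $O(1)$.
Together with (T3), this gives
\begin{equation}\label{mult}
d_P(P,\psi^nP)+n\Sigma\le Cn\log r_\psi+o(n).
\end{equation}

Let $\nu^\pm$ be the invariant laminations of $\psi$. Choose a thick point $X$
whose short marking comes from a hierarchy between them. Then each annular
projection of $X$ lies coarsely between those of $\nu^-$ and $\nu^+$
\cite{MM,Mi2}. The same holds for $\psi^nX$, so
\[
d_\gamma(X,\psi^nX)\le d_\gamma(\nu^-,\nu^+)+C
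\]
for every $\gamma$. For fixed $\gamma$, the projection of $\psi^jX$ is within
$C$ of that of $\nu^\pm$ once $\pm j$ is large. So, if the threshold in (T1) is
large, each orbit contributes at most $n+O(1)$ terms to the sum there. By (T2),
only orbits of short curves contribute. Hence
\[
n\log\lambda_\psi\le d_T(X,\psi^nX)\le C\bigl(d_P(P,\psi^nP)+n\Sigma\bigr)+O(1).
\]
We combine this with \eqref{mult} and let $n\to\infty$. This gives
$\log\lambda_\psi\le C\log r_\psi$.
\end{proof}

\end{document}
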